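# Rational endomorphisms of hypersurfaces: congruences independent of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a very general complex hypersurface of degree $d$ and any dimension $n\ge3$. We prove that, for every prime power $q\geq 3$, the degree of a dominant rational self-map of $X$ is congruent to $0$ or $1$ modulo $q^{\lfloor d/(2q+1)\rfloor}$. Previously such congruences were known for Fano hypersurfaces only modulo primes, and only for $d>3n/4$. We deduce that a self-map of degree greater than one has degree at least $\exp(\frac12 d\log d-O(d))$.

## 1. Introduction

Throughout, $X\subset\mathbb P^{n+1}_{\mathbb C}$ is a very general hypersurface of degree $d$ and dimension $n\ge3$. It suffices that its coefficients be algebraically independent over $\mathbb Q$. A *rational endomorphism* is a dominant rational self-map. A *uniruling degree* of a variety $V$ over a field $K$ is the degree of a finite $K$-extension $K(V)\subset L(\zeta)$, where $L\supset K$ is a field and $\zeta$ is transcendental over $L$.

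### Known results

Chen and Stapleton [CS, Theorem A] proved that if $p$ is a prime and
$$d\ge p\left\lceil\frac{n+3}{p+1}\right\rceil,\tag{1}$$
then every rational endomorphism of $X$ has degree $\equiv 0$ or $1 \pmod p$. Under the same hypothesis, Kollár [Ko1, Ko2] had shown that $p$ divides every uniruling degree. To my knowledge, this remains the best congruence for endomorphisms of Fano hypersurfaces. It says nothing for $p=2$, and so nothing when $d<3(n+3)/4$. Outside the Fano range, every rational endomorphism is birational [KO, Ch].

The related results also need $d$ to grow linearly with $n$. Fiammengo [Fi] proved that $X$ is not ruled for $d\ge2\lceil (n+2)/3\rceil$, and not birational to a conic bundle for $d\ge3\lceil (n+2)/4\rceil$. Chen, Ji and Stapleton [CJS] proved that $\operatorname{Bir}(X)$ is torsion-free under linear bounds such as $d\ge5\lceil (n+3)/6\rceil$.

Stable irrationality is now known in all dimensions, for $d\ge5$ by Hotchkiss [Ho] and for $d\geq 4$ by Böhning, von Bothmer, Pirutka and Zhang [BBPZ]. Stable birational invariants alone cannot restrict degrees of endomorphisms, since $X\times\mathbb P^1$ has endomorphisms of every degree.

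### New results

**Theorem A.** *Let $q\ge3$ be a prime power and $c=\lfloor d/(2q+1)\rfloor$. Then the degree $\lambda$ of every rational endomorphism of $X$ satisfies*
$$\lambda\equiv0\ \text{ or }\ 1\pmod{q^c}.$$
*Every uniruling degree of $X$ is divisible by $q^c$.*

The alternatives at different primes are linked. Put
$$M_d=\prod_q q^{\lfloor d/(2q+1)\rfloor},$$
where $q$ runs over $4$ and the odd primes, subject to $2q+8\le d$. The estimates of Chebyshev and Mertens give $\log M_d=\frac12d\log d+O(d)$.

**Theorem B.** *The degree $\lambda$ of every rational endomorphism of $X$ satisfies $\lambda\equiv0$ or $1\pmod{M_d}$. In particular, $\lambda=1$ or $\lambda\ge M_d$.*

**Corollary C.**

1. *If $d\ge7$, every element of finite order in $\operatorname{Bir}(X)$ has order a power of $3$. Hence $X$ is birational neither to an elliptic fibration with a section nor to a conic bundle.*
2. *If $d\ge7$ and $n\ge8$, then $\operatorname{Bir}(X)$ is torsion-free.*
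3. *If $d\ge5$ and $n\ge8$, every uniruling degree of $X$ is even. In particular, $X$ is not ruled.*

For example, $M_{100}=3^{14}\,4^{11}\,5^9\,7^6\cdots43$ works in every dimension, whereas (1) gives no restriction for $d=100$ and $n\ge130$.

In the Fano range, (1) implies $d\ge2p+1$ unless $d=2p=n+1$. That boundary case is the only Fano case of [CS] not contained in Theorem A.

The residue $0$ cannot be excluded, because $X$ is unirational for $n\gg d$ [BR]. For $d\le n$, families of lines show that the greatest common divisor of the uniruling degrees divides $d!$. So for unirulings, $\log M_d$ is asymptotically within a factor $2$ of the best possible.

### Method and credits

We degenerate $X$ so that one component is fibred in hypersurfaces $Y$ of degree $cq$ over an intersection of quadrics $Z$ with no nontrivial endomorphisms (§3). We then work over the non-closed field $\mathbb C(Z)$ and reduce $Y$ modulo $p$ to a union of $c$ quasilinear hypersurfaces. Inseparability forces the points of their common intersection to have degrees divisible by $q^c$ (§4). A topological degree on the dual simplex turns this into the congruence (§5).

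The specialization argument of Lemma 2.1 is that of [CS], following Matsusaka and Kollár. The first degeneration extends Mori's construction [Mo]. A fibration over a subvariety also appears as an exceptional component in [BBPZ], there a quadric bundle over a Segre variety. The birational geometry of quasilinear hypersurfaces was developed by Totaro [To] and Scully [Sc]. Working over a non-closed field is in the spirit of Rost's degree formula and of [CL].

## 2. Preliminaries

We write $\kappa(w)$ for the residue field of a valuation $w$. We use the following known facts, together with a theorem of Berkovich stated in §5.

**(F1)** *A very general complete intersection of dimension at least $3$, with ample or trivial canonical class, has no rational endomorphism other than the identity.*

Indeed, an endomorphism is birational, by [KO] in the ample case and by Xi Chen's theorem [Ch] in the trivial case. It is then an isomorphism in codimension one. The Picard group is generated by $\mathcal O(1)$, so the map is linear. Finally, the linear automorphism group is trivial [CPZ, Theorem 1.3]. We need [Ch] only when $n\in\{6,8,10\}$ or $d=n+2$.

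**(F2)** *A divisorial valuation centred in codimension at least $2$ on an excellent regular scheme has ruled residue field* (Abhyankar; see [Ko2, VI.1]).

**(F3)** *If $w$ is a valuation of $L(\zeta)$ and $\kappa(w)$ is transcendental over $\kappa(w|_L)$, then $\kappa(w)$ is a rational function field in one variable over a finite extension of $\kappa(w|_L)$* [Oh].

**(F4)** *An automorphism of a discrete valuation ring is trivial if it fixes a uniformizer, acts trivially on the residue field, and has finite order invertible in that field.*

By (F1), all our statements hold for $d\ge n+2$. From now on, $d\le n+1$.

We freely replace $\mathbb C$ by another algebraically closed field of characteristic zero and the same cardinality. Any two algebraically independent finite tuples of the same length in such fields correspond under a field isomorphism.

### Numerical conventions

Call $(q,c)$ *admissible* if $q$ is a power of a prime $p$, $c\ge1$, and $c(2q+1)\le d$. For $q=2$ we also require $c=1$ and $n\ge8$. Admissibility implies $n\ge6$, and $n\ge8$ if $p=2$. Put
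$$r=\begin{cases}n/2&n\in\{6,8,10\},\\ \lfloor (n-1)/2\rfloor&\text{otherwise,}\end{cases}\qquad k=n+1-r.$$
Then $r\ge3$ and $1\le k-r\le3$, with $k-r=3$ only if $r\ge5$.

Put $s=r-2c+1$. Let $\gamma=\binom{s+1}2$ if $p$ is odd, and $\gamma=\binom s2$ if $p=2$. Then
$$r>2c,\qquad r+1-c+\gamma>k.\tag{2}$$
For $c=1$, this holds because $\gamma\ge3$, and $\gamma\ge6$ when $r\ge5$. For $c\ge2$, we have $r\ge(c(2q+1)-3)/2$. This gives $s\ge c+1$ for odd $p$ and $s\ge c+2$ for $p=2$. Hence $\gamma\ge\binom{c+2}2\ge c+3$, which proves (2).

### Specialization

**Lemma 2.1.** *Let $\kappa$ be a field of characteristic zero. Let $\mathcal X$ be a projective strictly semistable scheme over $\kappa[[t]]$ whose special fibre consists of two geometrically integral components $A,A'$ that meet. Suppose that $N$ divides every uniruling degree of $A$, and that there is no dominant rational map $A'\dashrightarrow A$. Let $V$ be the generic fibre over $\kappa((t^{1/e}))$, and let $v_A$ be the valuation of its function field defined by $A$.*

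1. *Every uniruling degree of $V$ is divisible by $N$.*
2. *Let $\phi$ be a rational endomorphism of $V$. If $\phi$ fixes $v_A$, it induces a rational endomorphism $\phi_A$ of $A$, and $\deg\phi\equiv\deg\phi_A\pmod N$. Otherwise, $N\mid\deg\phi$.*

*Proof.* The degree of a finite extension of the function field of $V$ is
$$\sum_{w\mid v_A}e_w\,[\kappa(w):\kappa(A)],$$
where $e_w$ is the ramification index. Each $\kappa(w)$ has transcendence degree $\dim A$ over $\kappa$.

If the extension is $L(\zeta)$, then $\kappa(w|_L)$ has smaller transcendence degree. So each $\kappa(w)$ is ruled by (F3), which proves (1).

For (2), the base change of $\mathcal X$ has a regular model whose special fibre consists of $A$, $A'$ and $\mathbb P^1$-bundles over $A\cap A'$. By (F2), each $w$ is $v_A$ or $v_{A'}$, or has ruled residue field. The hypothesis excludes $v_{A'}$, and the ruled terms are divisible by $N$. If $w=v_A$ occurs, then $e_w=1$, since $t^{1/e}$ is a uniformizer. ∎

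## 3. Reduction to a hypersurface over a function field

Let $Z=\{g_1=\dots=g_k=0\}\subset\mathbb P^{n+1}$ be a very general intersection of quadrics, and put $K=\mathbb C(Z)$. Then $\dim Z=r$ and $\omega_Z=\mathcal O(k-r-1)$. Thus $H^0(Z,\Omega^r)\ne0$, the variety $Z$ is not uniruled, and (F1) applies to it.

For $d>2m$, a *form of type $(d,m)$* is a form in $y_0,\dots,y_k$ of the shape
$$\Phi=\sum_{|\nu|=m}a_\nu\,y_0^{\nu_0}\cdots y_k^{\nu_k},\qquad a_\nu\in\mathbb C[x_1,\dots,x_{n+1}],\quad \deg a_\nu\le d-2(m-\nu_0).$$
It defines a hypersurface $Y\subset\mathbb P^k_K$. We call $Y$ *generic of type $(d,m)$* if the coefficients of all the $g_i$ and $a_\nu$ are algebraically independent over $\mathbb Q$. Such a $Y$ is smooth. It is Fano, because $2m<n+1<2k$.

**Proposition 3.1.** *Let $Y$ be generic of type $(d,m)$, and let $N\ge2$. Suppose that, over $K$, every uniruling degree of $Y$ is divisible by $N$ and every rational endomorphism of $Y$ has degree $\equiv1\pmod N$.*

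*Then every uniruling degree of $X$ is divisible by $N$, and every rational endomorphism of $X$ has degree $\equiv0$ or $1\pmod N$. If $\operatorname{Bir}(X)$ has an element of prime order, then $\operatorname{Bir}_K(Y)$ has an element of the same order.*

*Proof.* Homogenize $a_\nu$ to degree $d-2(m-\nu_0)$, and consider the family of degree $d$ hypersurfaces
$$\sum_\nu a_\nu\,t^{\nu_0}g_1^{\nu_1}\cdots g_k^{\nu_k}=0.\tag{3}$$
Its coefficients are algebraically independent over $\mathbb Q$, because of the term $t^ma_{(m,0,\dots,0)}$. So we may take $X$ to be (3) over $\bigcup_e\mathbb C((t^{1/e}))$.

Blow up $Z\times\{0\}$ in $\mathbb P^{n+1}\times\mathbb A^1$. The central fibre is the transverse union of the exceptional divisor and $\operatorname{Bl}_Z\mathbb P^{n+1}$. The polynomials (3) generate the $m$th power of the ideal sheaf of the centre, twisted by $\mathcal O(d)$. They therefore define a base point free system on the blowup. This system is ample on both components of the central fibre, since $d>2m$.

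By Bertini's theorem, the strict transform of (3) is strictly semistable, with two components. The component $A$ in the exceptional divisor maps to $Z$ with generic fibre $Y$. The other component $A'$ is a smooth ample divisor in $\operatorname{Bl}_Z\mathbb P^{n+1}$. By the Lefschetz theorem, $H^0(A',\Omega^r)=0$. Hence $A'$ dominates neither $Z$ nor $A$.

If $\mathbb C(A)\subset L(\zeta)$ is a finite extension, then $K\subset L$, because $Z$ is not uniruled. So every uniruling degree of $A$ is a uniruling degree of $Y$ over $K$.

The general fibre of $A\to Z$ is rationally connected and $Z$ is not uniruled. So a rational endomorphism of $A$ descends to $Z$, where it is the identity by (F1). It is therefore a rational endomorphism of $Y$ over $K$. The two congruences now follow from Lemma 2.1.

Finally, an element $\phi\in\operatorname{Bir}(X)$ fixes $v_A$, since $N\nmid1$. If $\phi$ has prime order, then $\phi_A\neq\mathrm{id}$ by (F4). ∎

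Theorem A follows from Proposition 3.1 and the next result, which is proved in §§4–5.

**Theorem 3.2.** *Let $(q,c)$ be admissible, and let $Y$ be generic of type $(d,cq)$. The following hold over $K$.*

1. *Every uniruling degree of $Y$ is divisible by $q^c$.*
2. *Every rational map $Y\dashrightarrow Y$ is dominant and has degree $\equiv1\pmod{q^c}$.*
3. *Every element of finite order in $\operatorname{Bir}_K(Y)$ has order a power of $p$.*
4. *If $c=1$, every closed point of $Y$ has degree divisible by $q$.*

## 4. Quasilinear hypersurfaces

Fix an admissible pair $(q,c)$. Put $\mathbb F=\overline{\mathbb F}_p$ and $[c]=\{1,\dots,c\}$. Let $Z_0\subset\mathbb A^{n+1}_{\mathbb F}$ be defined by general quadratic polynomials $g_1,\dots,g_k$, and put $K_0=\mathbb F(Z_0)$. Choose general polynomials $h_{ij}$ of degree at most $1$ on $\mathbb A^{n+1}$, and set
$$f_i=\sum_{j=0}^kh_{ij}\,y_j^q\qquad(i\in[c]).$$
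For $\emptyset\ne J\subset[c]$, let $S_J=\{f_j=0:j\in J\}\subset\mathbb P^k_{K_0}$. Over $K_0^{1/q}$, this scheme is defined by the $q$th powers of $|J|$ independent linear forms, so it is irreducible. Let $\eta_J$ be its generic point. Write $S=S_{[c]}$ and $\eta=\eta_{[c]}$.

For a field $L\supset K_0$, let $z\in Z_0(L)$ be the tautological point. For $y\in L^{k+1}\setminus 0$, consider the affine-linear function
$$\ell_{i,y}=\sum_jy_j^q\,h_{ij}\quad\text{on }\mathbb A^{n+1}_L.$$
Then $f_i(y)=\ell_{i,y}(z)$. Since $q$th powers have zero differential, the differential of $f_i$ on $Z_0\times\mathbb P^k$ at $(z,y)$ is the differential of $\ell_{i,y}$ on $T_zZ_0$.

Call $y$ *transverse* if these differentials, for those $i$ with $f_i(y)=0$, are linearly independent. This is a Zariski open condition.

If a function on $Z_0$ has zero differential at $z$, its *Hessian* is the polar form of its quadratic term. This is a symmetric form on $T_zZ_0$, and it is alternating if $p=2$.

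**Lemma 4.1.** *For general $(g,h)$ and each $J$, the following hold for $y=\eta_J$.*

1. *The point $y$ is transverse, and $f_i(y)\ne0$ for $i\notin J$. In particular, $S_J$ is integral.*
2. *Let $y'\ne y$ be a point of $\mathbb P^k$ over an algebraically closed extension of $K_0(S_J)$, with $f_i(y')=0$ for $i\in I$. Consider the functions*
$$\ell_{j,y}\ \ (j\in J),\qquad \ell_{i,y'}\ \ (i\in I),\tag{4}$$
*and let $T\subset T_zZ_0$ be the common kernel of their differentials. Suppose these differentials are dependent on $T_zZ_0$. Then some linear combination of the functions (4) has zero differential on $T_zZ_0$, and the restriction of its Hessian to $T$ has radical of dimension at most $r-2c$.*

*Proof.* Consider the tuples $(g,h,z,y)$ such that the $g_a$ vanish at $z$ with independent differentials, and $\ell_{j,y}(z)=0$ for $j\in J$. They form an open subset of a vector bundle over $\mathbb A^{n+1}\times\mathbb P^k$, hence an irreducible variety. The stated conditions on $(z,y)$ are constructible, so it suffices to verify them for a general tuple.

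Fix $z$, $y$ and the linear parts of the $g_a$ at $z$. The remaining parameters are $h$ and the quadratic parts $Q_a$ of the $g_a$. Condition (1) clearly holds for general $h$, since $r\geq c$. It implies that the complete intersection $S_J$ is generically reduced, and so is reduced.

For (2), fix also $I$ and $y'\ne y$, and put $\beta=|I|+|J|\le 2c<r$. The vectors $(y_j^q)$ and $(y_j'^q)$ are independent. So, as $h$ varies, the functions (4) vary freely, subject only to $\ell_{j,y}(z)=0$ for $j\in J$. Vanishing of the other functions at $z$ imposes $|I|$ conditions. We count the parameters for which (2) fails at $y'$.

Linear dependence of the functions (4) themselves imposes $n+2-\beta$ further conditions. The total is $n+2-|J|>k$.

Suppose instead that the functions are independent. Dependence of their differentials on $T_zZ_0$ imposes $r+1-\beta$ conditions on $h$. For such an $h$, choose a nonzero combination $\ell$ with zero differential on $T_zZ_0$. It is a combination of the linear parts of the $g_a$, with coefficients $\alpha_a$ not all zero. Hence $\ell=-\sum\alpha_aQ_a$ on $Z_0$.

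The Hessian of $\ell$ on $T$ is therefore a surjective linear function of $(Q_a)$, with values in the symmetric forms on $T$ (alternating forms if $p=2$). Having a radical of dimension at least $s=r-2c+1$ imposes at least $\gamma$ conditions. By the numerical inequality (2) of §2, the total number of conditions is at least
$$|I|+(r+1-\beta)+\gamma\ \ge\ r+1-c+\gamma\ >\ k.$$

In both cases the codimension exceeds $k$, and $y'$ varies in a $k$-dimensional family. So general parameters work for all $y'$. ∎

**Proposition 4.2.** *Let $L_0$ be a finitely generated purely transcendental extension of $K_0(S_J)$, and let $L/L_0$ be finite. Let $y'\in\mathbb P^k(L)$ be different from the tautological point $\eta_J\in\mathbb P^k(L)$. Put $I=\{i:f_i(y')=0\}$.*

*Then $q^{|I|}$ divides $[L:L_0]$. If $y'$ is not transverse, then $q^c$ divides $[L:L_0]$.*

*Proof.* For any field $L\supset K_0$, put
$$B_L=L^q\otimes_{K_0^q}K_0\ \cong\ L\otimes_{K_0}K_0^{1/q}.$$
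This is a local Artin ring of dimension $q^r$ over $L^q$. Let $\mathfrak n$ be its maximal ideal. Its residue field is $K_0L^q$, so its length
$$\mu(L)=q^r/[K_0L^q:L^q]$$
is a power of $p$.

The length is unchanged by purely transcendental extensions of $L$. For $L=K_0(S_J)$, it is the multiplicity of $S_J\otimes K_0^{1/q}$, which is $q^{|J|}$. Thus $\mu(L_0)=q^{|J|}$. Computing $[K_0L^q:L_0^q]$ in two ways gives
$$[L:L_0]=[K_0L^q:K_0L_0^q]\cdot\mu(L)/q^{|J|}.\tag{5}$$

Choose a separating transcendence basis $z_1,\dots,z_r$ of $K_0/\mathbb F$. Then
$$B_L\otimes_{L^q}\overline L=\overline L[\epsilon_1,\dots,\epsilon_r]/(\epsilon_1^q,\dots,\epsilon_r^q),\qquad \epsilon_a=1\otimes z_a-z_a\otimes1.$$
This is the ring of truncated Taylor expansions on $Z_0$ at $z$. So elements of $B_L$ have differentials on $T_zZ_0$, taken over $\overline L$. The derivations $\partial_a=\partial/\partial z_a$ of $K_0$ act on $B_L$ and extend to $\partial/\partial\epsilon_a$.

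Let $V\subset T_zZ_0$ be the common kernel of the differentials of all elements of $\mathfrak n$. Choose $\operatorname{codim}V$ elements of $\mathfrak n$ with independent differentials. They are part of a coordinate system, so the quotient of $B_L$ by them has dimension $q^{\dim V}$ over $L^q$. This quotient surjects onto $K_0L^q$. Hence
$$\mu(L)\ge q^{\operatorname{codim}V}.\tag{6}$$

The functions (4) define elements $b_1,\dots,b_\beta\in\mathfrak n$, where $\beta=|I|+|J|$. Thus $V\subset T$. If their differentials are independent, then $y'$ is transverse and $\operatorname{codim}V\ge\beta$. In this case (5) and (6) finish the proof.

Suppose the differentials are dependent. Their coefficients lie in $K_0L^q$, so the space of relations is spanned by relations $(\alpha_\nu)$ with entries in that field. Lift such a relation to elements $\tilde\alpha_\nu\in B_L$. Then $\sum_\nu\tilde\alpha_\nu\,\partial_ab_\nu\in\mathfrak n$ for every $a$.

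Evaluate the differential of this element on $\xi\in V$, multiply by the $a$th coordinate of a vector $\xi'\in T$, and sum over $a$. We obtain
$$0=\sum_\nu \mathrm d\tilde\alpha_\nu(\xi)\,\mathrm db_\nu(\xi')+\operatorname{Hess}\Big(\sum_\nu\alpha_\nu b_\nu\Big)(\xi,\xi').$$
The first sum vanishes because $\xi'\in T$. By linearity, for every relation, $V$ lies in the radical of the corresponding Hessian on $T$.

Lemma 4.1(2) now gives $\operatorname{codim}V\ge2c\ge c+|J|$. So $q^c$ divides $[L:L_0]$, by (5) and (6). ∎

## 5. Proof of Theorem 3.2

Put $m=cq$ and $N=q^c$.

### 5.1. A model in mixed characteristic

Let $W$ be the ring of Witt vectors of $\mathbb F$. Choose a general form $G_0$ of degree $m$ in $y$ whose coefficients are polynomials of degree at most $1$ on $\mathbb A^{n+1}_{\mathbb F}$. These forms give a very ample system on $Z_0\times\mathbb P^k$. So, on the transverse locus, $\{G_0=0\}$ is transverse to all intersections of the divisors $\{f_i=0\}$. In particular, $G_0(\eta_J)\ne0$ for all $J$.

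Lift the $g_a$ and $h_{ij}$ to $W$, and lift $G_0$ to a form $G$ of type $(d,m)$. Since $c\le d-2m$, the form
$$\Phi=f_1\cdots f_c-pG$$
has type $(d,m)$. Each residue class in $W$ is uncountable, so the lifts can be chosen to make the coefficients of the $g_a$ and $\Phi$ algebraically independent over $\mathbb Q$. We may therefore replace $\mathbb C$ by the algebraic closure of $W[1/p]$ and take $Y=\{\Phi=0\}$.

Any given self-map, uniruling or closed point descends, with the same degree, to a finite extension $E$ of $W[1/p]$. Fix such an $E$, with ring of integers $R$ and uniformizer $\varpi$. In the rest of this section, $K=E(Z)$ and $F=K(Y)$. The special fibre $Z_0$ defines a discrete valuation of $K$ with uniformizer $\varpi$ and residue field $K_0$. We normalize it so that $p$ has value $1$.

For a field $F'\supset K$, let $\mathcal V(F')$ be the set of real valuations extending this one. Give it the weakest topology in which all the maps $w\mapsto w(a)$ are continuous.

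Let $y\in Y(F')$ and $w\in\mathcal V(F')$. Scale $y$ so that $\min_jw(y_j)=0$. Its *reduction* is a $\kappa(w)$-point of $\bigcup_iS_{\{i\}}$, and its *centre* is the image of that point in the scheme $\mathbb P^k_{K_0}$. The set of $w$ for which the centre lies in a given Zariski open set is closed in $\mathcal V(F')$.

Let $\Delta=\{u\in\mathbb R_{\ge0}^c:\sum u_i=1\}$, with relative boundary $\partial\Delta$ and relative interior $\Delta^\circ$. For $c=1$, the boundary is empty. Define
$$\tau_y(w)=\frac{(t_1,\dots,t_c)}{t_1+\dots+t_c},\qquad t_i=\min\{1,w(f_i(y))\}.\tag{7}$$
The equation $\Phi=0$ gives $\sum t_i\ge1$, so $\tau_y:\mathcal V(F')\to\Delta$ is continuous. The support of $\tau_y(w)$ is the set of $i$ for which $f_i$ vanishes at the reduction. In particular,
$$S(\kappa(w))=\emptyset\quad\Longrightarrow\quad\tau_y(w)\in\partial\Delta.\tag{8}$$
Since $S$ is projective, the property of having no point of $S$ is preserved by purely transcendental field extensions.

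For the generic point $y\in Y(F)$, we write simply $\tau$. We call $u\in\Delta$ *irrational* if its coordinates are linearly independent over $\mathbb Q$.

### 5.2. The skeleton

We use the following theorem of Berkovich [Be, Theorem 5.2 and its proof]; see also [GRW, §4].

> Let $\mathfrak X$ be a formal $R$-scheme that is Zariski locally étale over the product of a torus and $\{x_1\cdots x_a=p\}$. Its analytic generic fibre has a deformation retraction $(x,\rho)\mapsto x_\rho$, $0\leq\rho\leq1$, onto the skeleton of monomial points. The point $x_1$ is centred at the generic point of the stratum containing the centre of $x$. On a chart $\operatorname{Spf}\mathcal A$, the homotopy comes from an action of a formal torus,
> $$\mathcal A\to\mathcal A[[T_1,T_2,\dots,T_n]],\qquad b\mapsto\sum_\nu b_\nu T^\nu,\quad b_0=b,$$
> where $n$ is the relative dimension. For $\rho<1$ it is given by $|b(x_\rho)|=\max_\nu|b_\nu(x)|\rho^{|\nu|}$.

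Near $\eta_J$, our model has the equation $\prod_{j\in J}f_j=p\cdot(\text{unit})$, and the $f_j$ are part of a coordinate system. So each $u\in\Delta$ with support $J$ determines a monomial valuation $v_u\in\mathcal V(F)$ centred at $\eta_J$, with $\tau(v_u)=u$. The map $u\mapsto v_u$ is continuous, and $\kappa(v_u)$ is purely transcendental over $K_0(S_J)$.

**Lemma 5.1.** *Suppose that $y\in Y(F')$ has centre $\eta$ at $w$, and that $u=\tau_y(w)$ is irrational. Then $y$ lies over the generic point of $Y$, and $w\circ y^*=v_u$.*

*Proof.* The local ring $\mathcal O$ of the model at $\eta$ has maximal ideal $(\varpi,f_1,\dots,f_c)$. The product $f_1\cdots f_c$ is a unit times $\varpi^e$, where $e$ is the ramification index of $E$. The monomials $\varpi^bf^\nu$ with $0\le b<e$ have the pairwise distinct values $\sum_i(\nu_i+b/e)u_i$.

Modulo monomials of arbitrarily large value, every element of $\mathcal O$ is a finite sum of distinct such monomials with unit coefficients. Its value is therefore determined by $u$. Thus $w\circ y^*=v_u$ on $\mathcal O$, and in particular $y^*$ is injective. ∎

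Let $\mathcal V^\circ\subset\mathcal V(F)$ be the closed set of valuations with transverse centre.

**Lemma 5.2.** *There is a continuous map $\mathcal V^\circ\times[0,1]\to\mathcal V(F)$, $(w,\rho)\mapsto w_\rho$, with $w_0=w$, such that:*

1. *$w_1=v_u$ for some $u$ whose support is contained in that of $\tau(w)$;*
2. *for $\rho<1$, the field $\kappa(w_\rho)$ embeds over $K_0$ in a purely transcendental extension of $\kappa(w)$.*

*Proof.* Consider the $W$-scheme $\{\Phi=0\}\subset Z\times\mathbb P^k$, with the non-transverse points of its special fibre removed. Where $G\ne0$, it is strictly semistable. Where $G=0$, it is locally smooth over $\{x_1\cdots x_a=px_0\}$. Here $x_0=G$, and $x_1,\dots,x_a$ are, up to units, the $f_i$ that vanish.

Blow up the ideals $(f_1\cdots f_j,p)$ for all $j$. The resulting charts have the form
$$x_1\cdots x_{j-1}t=p,\qquad x_j=tx_j',\qquad x_0=x_j'x_{j+1}\cdots x_a.$$
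They are strictly semistable, and $x_0$ vanishes identically on no stratum. The blowup is an isomorphism where $G\ne0$. So the generic points of the strata dominating $Z_0$ are exactly the $\eta_J$.

Apply Berkovich's theorem to the formal completion over $R$. The set $\mathcal V^\circ$ consists of the analytic points that are valuations of $F$ and whose centres lie over the generic point of $Z_0$. The homotopy preserves both properties, and (1) follows.

For $0<\rho<1$, the formula for the homotopy embeds $(F,w_\rho)$ in the completion of a rational function field over $(F,w)$, with the Gauss norm of radius $\rho$. The residue field of that completion is purely transcendental over $\kappa(w)$. Each $b\in\mathcal A$ maps to $b$ plus terms of norm less than $1$. So the embedding of residue fields is the identity on $K_0$. This proves (2). ∎

### 5.3. A degree modulo $N$

Let $x\in Y(F')$ lie over the generic point, and suppose that $x^*:F\to F'$ has finite degree $\lambda$. Put
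$$P=\{w\in\mathcal V(F'):w\circ x^*=v_u\text{ for some }u\in\Delta\},\qquad \pi=\tau_x:P\to\Delta.$$
For $w\in P$, let $n(w)$ be the degree of the extension of completions. We use three standard properties.

- For each $u$, we have $\sum_{\pi(w)=u}n(w)=\lambda$.
- The residue degree $[\kappa(w):\kappa(v_{\pi(w)})]$ divides $n(w)$, by Ostrowski's lemma.
- The space $P$ is compact Hausdorff, and the weighted fibres of $\pi$ vary continuously. That is, given disjoint neighbourhoods $U_j$ of the points $w_j$ of a fibre, every sufficiently nearby fibre lies in $\bigcup U_j$ and has total weight $n(w_j)$ in $U_j$.

The last property is the local structure of a finite étale map of Berkovich spaces. Concretely, for $a\in F'^\times$, the values $w(a)$ counted with multiplicities $n(w)$ are read off from the Newton polygon of the characteristic polynomial of $a$. This polygon varies continuously with $u$, and weak approximation separates the $w_j$.

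Define
$$P^*=\{w\in P:N\nmid n(w)\},\qquad Q=\overline{P^*},\qquad Q_0=\overline{P^*\cap\pi^{-1}(\partial\Delta)}.$$

**Lemma 5.3.** *Let $y\in Y(F')$ be any point.*

1. *If $w\in P^*\cap\pi^{-1}(\partial\Delta)$, then $S(\kappa(w))=\emptyset$. Hence $\tau_y(Q_0)\subset\partial\Delta$.*
2. *For every $w\in Q$, the centre of $y$ at $w$ is transverse.*
3. *If $w\in Q$ and $u=\tau_y(w)$ is irrational, then $y$ lies over the generic point of $Y$, and $w\circ y^*=v_u$.*

*Proof.* Let $w\in P^*$, and let $J$ be the support of $\pi(w)$. Then $N$ does not divide $[\kappa(w):\kappa(v_{\pi(w)})]$. By Proposition 4.2 and Lemma 4.1(1), every point of $\mathbb P^k(\kappa(w))$ is transverse, and the only possible point of $S(\kappa(w))$ is $\eta_J$. This point lies in $S$ only if $J=[c]$. Using (8) and passing to closures, we get (1) and (2).

In (3), the point $u$ is interior. So $w$ is a limit of points $w'\in P^*$ with $\tau_y(w')\in\Delta^\circ$. At each such $w'$, the centre of $y$ is $\eta$. Hence the centre at $w$ lies in every Zariski neighbourhood of $\eta$. It also lies in $S$, so it is $\eta$. Now apply Lemma 5.1. ∎

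Put $\Lambda=\mathbb Z/N$, and restrict $\pi$ to $Q$. Points of $P\setminus Q$ have weight zero in $\Lambda$. By continuity of the weighted fibres, the formula
$$(a_w)_w\longmapsto\sum_wn(w)\,a_w$$
defines a map of sheaves $\pi_*\Lambda_Q\to\Lambda_\Delta$. By the definition of $Q_0$, it takes sections vanishing on $Q_0$ to sections vanishing on $\partial\Delta$. Since $\pi$ is proper with finite fibres, we obtain a map in sheaf cohomology
$$\operatorname{tr}:H^{c-1}(Q,Q_0;\Lambda)\longrightarrow H^{c-1}(\Delta,\partial\Delta;\Lambda)=\Lambda\,\theta,$$
where $\theta$ is an orientation class.

For a continuous map of pairs $\sigma:(Q,Q_0)\to(\Delta,\partial\Delta)$, define $D(\sigma)\in\Lambda$ by
$$\operatorname{tr}(\sigma^*\theta)=D(\sigma)\,\theta.$$
It has the following properties.

- **(D1)** $D$ is invariant under homotopies of pairs, and $D(\pi)=\lambda$.
- **(D2)** If $\sigma$ misses a point of $\Delta^\circ$, then $D(\sigma)=0$.
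- **(D3)** If $\sigma^{-1}(u)=\{w\}$ for some $u\in\Delta^\circ$, and $\sigma=\pi$ near $w$, then $D(\sigma)=n(w)$.

Property (D1) follows from homotopy invariance of cohomology for compact pairs, and from $\sum n(w)=\lambda$. For the other two, represent $\theta$ by a compactly supported class on a small open ball $O$ around the given point. In (D2), $\sigma^{-1}(O)$ is empty. In (D3), it is an open and closed part of $\pi^{-1}(O)$, of total weight $n(w)$ in $\Lambda$, on which $\sigma=\pi$.

### 5.4. Unirulings: proof of 3.2(1)

Let $F'=L(\zeta)$ be an extension of $F$ of degree $\lambda$, and let $x\in Y(F')$ be the corresponding point. It defines a morphism $\mathbb P^1_L\to Y$. Let $y\in Y(L)$ be its value at $\zeta=0$.

The transcendence degree of $L/K$ is $\dim Y-1$, so $y$ does not lie over the generic point. By Lemma 5.3(3), $\tau_y|_Q$ misses every irrational point. Thus $D(\tau_y)=0$.

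Over $F'$, the points $x$ and $y$ lie on this rational curve. Parametrize it by binary forms in $z_0,z_1$ without common zero, with value $x$ at $(1,0)$ and $y$ at $(0,1)$. For $w\in Q$ and $\rho\in[0,1]$, extend the absolute value $p^{-w}$ to $F'[z_0,z_1]$ by the Gauss seminorm with $|z_0|=1-\rho$ and $|z_1|=\rho$. Applying (7) to the parametrization gives a homotopy from $\pi$ to $\tau_y$.

For $0<\rho<1$, the residue field of this Gauss norm is purely transcendental over $\kappa(w)$. By Lemma 5.3(1) and (8), the homotopy keeps $P^*\cap\pi^{-1}(\partial\Delta)$ in $\partial\Delta$. By continuity, it keeps $Q_0$ there too. Hence
$$\lambda=D(\pi)=D(\tau_y)=0\quad\text{in }\Lambda.\qquad∎$$

### 5.5. Self-maps: proof of 3.2(2) and (3)

Regard a rational self-map as a point $\psi\in Y(F)$. Let $u\in\Delta$ have support $J$. Proposition 4.2, with $L=L_0=\kappa(v_u)$, shows that the reduction of $\psi$ at $v_u$ is the tautological point $\eta_J$. In particular,
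$$\operatorname{supp}\tau_\psi(v_u)=\operatorname{supp}u.\tag{9}$$

Let $v$ be the valuation at the first vertex of $\Delta$. It is discrete, with uniformizer $\varpi$. By the previous paragraph, $\psi^*$ is a local endomorphism of its valuation ring that fixes $\varpi$ and induces the identity on the residue field. So $\psi^*$ is injective, and $\psi$ is dominant. Statement (3) now follows from (F4).

Apply §5.3 with $F'=F$ and $x=\psi$, so that $\lambda=\deg\psi$ and $\pi=\tau_\psi$. We have just shown that $v\in P$ and $n(v)=1$. We compute $D(\tau)$ in two ways.

*Step 1: $D(\tau)=\lambda$.* By Lemma 5.3(2), $Q\subset\mathcal V^\circ$. Use Lemma 5.2 to define
$$H(w,\rho)=\tau_\psi(w_\rho),\qquad H(\cdot,0)=\pi.$$
Let $w\in P^*\cap\pi^{-1}(\partial\Delta)$ and $\rho<1$. Then $S(\kappa(w_\rho))=\emptyset$, by Lemmas 5.3(1) and 5.2(2). By (8) and continuity, $H(Q_0\times[0,1])\subset\partial\Delta$.

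By (9) and Lemma 5.2(1), the support of $H(w,1)$ is contained in that of $\tau(w)$. Since $\tau(Q_0)\subset\partial\Delta$, the straight-line homotopy from $H(\cdot,1)$ to $\tau$ is also a homotopy of pairs. Hence $D(\tau)=D(\pi)=\lambda$.

*Step 2: $D(\tau)=1$.* Every $a\in F^\times$ is a power of $\varpi$ times a $v$-unit, so $v(\psi^*a/a-1)>0$. For the finitely many functions $a=y_j/y_0$ and $a=f_i/y_0^q$, these inequalities hold on an open neighbourhood $U$ of $v$ in $\mathcal V(F)$. On $U$ we therefore have $\tau_\psi=\tau$.

Choose an irrational $u$ close to the first vertex, so that $v_u\in U$. At $v_u$, the point $\psi$ has centre $\eta$, and $\tau_\psi(v_u)=u$. Lemma 5.1 gives $v_u\circ\psi^*=v_u$, so $v_u\in P$.

Since $n(v)=1$, continuity of the weighted fibres gives $n(v_u)=1$ once $u$ is close enough to the vertex. Thus $v_u\in Q$. By Lemma 5.3(3), it is the only point of $Q$ with $\tau=u$. Property (D3) gives $D(\tau)=1$.

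Together, the two steps give $\lambda\equiv1\pmod N$. ∎

### 5.6. Closed points: proof of 3.2(4)

Let $c=1$. A closed point of $Y$ specializes to a zero-cycle of the same degree on $S$. Extend scalars to $L_0=K_0(S)$. No point of the resulting cycle is the tautological point, since each lies over a closed point of $S$. By Proposition 4.2, each has degree divisible by $q$. ∎

This completes the proofs of Theorem 3.2 and Theorem A.

## 6. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Let $q$ be $4$ or a prime at least $5$, with $2q+8\le d$. It suffices to show that $\lambda\equiv0$ or $1\pmod{3q}$. Indeed, the residue given by Theorem A for $q$ then agrees with the one for $3$, and the Chinese remainder theorem applies.

Put $m=q+3$. Take forms $\Phi_1,\Phi_2,\Phi_3$ of types $(2q+1,q)$, $(7,3)$ and $(d,m)$ over the same $Z$, with all coefficients algebraically independent. Put $K=\mathbb C(Z)$ and $Y_i=\{\Phi_i=0\}$. Over the algebraic closure of $\mathbb C((t))$, the equation
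$$\Phi_1\Phi_2=t\,\Phi_3$$
defines a generic hypersurface $Y$ of type $(d,m)$. Over $K[[t]]$, blowing up $(\Phi_1,t)$ gives a strictly semistable model with two components, birational to $Y_1$ and $Y_2$.

There is no rational map over $K$ between $Y_1$ and $Y_2$ in either direction. Indeed, general lines cut out zero-cycles of degrees $q$ and $3$ on any dense open subsets of $Y_1$ and $Y_2$. By Theorem 3.2(4), all zero-cycles on $Y_1$ and $Y_2$ have degrees divisible by $q$ and $3$, respectively.

A self-map or uniruling of $Y$ is defined over some field $\mathbb C((t^{1/e}))(Z)\subset K((t^{1/e}))$. Extending scalars to the larger field preserves the degree of a self-map. It splits a uniruling degree into a sum of uniruling degrees. So Lemma 2.1(1), applied to each component, shows that $3q$ divides every uniruling degree of $Y$.

A rational endomorphism $\psi$ of $Y$ specializes to a rational map $Y_1\dashrightarrow Y_1\cup Y_2$. Its image must lie in $Y_1$. By Theorem 3.2(2), this map is dominant and has degree $\equiv1\pmod q$. Thus $\psi$ fixes the valuation of $Y_1$, and Lemma 2.1(2) gives $\deg\psi\equiv1\pmod q$. The same argument with $Y_2$ gives $\deg\psi\equiv1\pmod3$. Now apply Proposition 3.1 with $N=3q$. ∎

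*Proof of Corollary C.* If $(q,1)$ is admissible, Proposition 3.1 and Theorem 3.2(3) show that every element of prime order in $\operatorname{Bir}(X)$ has order $p$.

Taking $q=3$ proves (1), since conic bundles and elliptic fibrations with a section have birational involutions. Taking both $q=2$ and $q=3$ proves (2). Statement (3) follows from Proposition 3.1 and Theorem 3.2 with $(q,c)=(2,1)$. ∎
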